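\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,cite}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\tilde{f}}
\newcommand{\It}{\tilde{I}}
\newcommand{\Ht}{\widetilde{H}}

\begin{document}
\begin{center}
{\Large\bf Infinitely many nonradial solutions for a superlinear elliptic problem without oddness}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
\noindent We prove that the Dirichlet problem for $-\Delta u=f(u)$ in a disc has infinitely many
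nonradial solutions when $f$ has superlinear power growth, with no oddness assumption.
When the growth is subcubic, there are infinitely many solutions under an arbitrary forcing term.

\section{Introduction}
Let $\Omega$ be the unit disc in $\R^2$, let $p>1$, and let $f\in C^1(\R)$ satisfy
\begin{equation}\label{hyp}
\lim_{s\to\pm\infty}\frac{f'(s)}{|s|^{p-1}}=\lambda_\pm\in(0,+\infty).
\end{equation}
The two limits may differ, and nothing is required of $f$ on bounded sets. Examples are
$a(s^+)^p-b(s^-)^p$ with $a,b>0$, the sum $|s|^{p-1}s+|s|^q$ with $1<q<p$, and every polynomial of odd
degree at least three with positive leading coefficient. We set
$$
F(s)=\int_0^sf,\qquad I(u)=\frac12\int_\Omega|\nabla u|^2-\int_\Omega F(u).
$$
We shall prove
\begin{Thm}\label{main}
{\rm (i)} For every integer $\ell\geq1$, the problem
\begin{equation}\label{free}
-\Delta u=f(u)\quad\mbox{in}\ \Omega,\qquad u\in H^1_0(\Omega),
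\end{equation}
has an unbounded sequence of nonradial solutions invariant under the rotation by $2\pi/\ell$.
If $\theta<\frac{p-1}{p+3}$ and $E$ is large, then $I$ takes at least $E^\theta$ distinct values in $[0,E]$
on solutions of this kind.

{\rm (ii)} Assume $p<3$. For every $h\in L^2(\Omega)$, the problem
\begin{equation}\label{forced}
-\Delta u=f(u)+h(x)\quad\mbox{in}\ \Omega,\qquad u\in H^1_0(\Omega),
\end{equation}
has an unbounded sequence of weak solutions.
\end{Thm}

For odd superlinear subcritical nonlinearities, Ambrosetti and Rabinowitz \cite{AR} obtained infinitely many
solutions in any bounded domain. How far oddness can be dispensed with is an old question.
Under the usual conditions at the origin, three nontrivial solutions are found in \cite{W}.
The perturbation methods of \cite{BB1}, \cite{S1} and \cite{R}, sharpened by Morse index estimates in
\cite{BL} and \cite{T}, give infinitely many solutions when the nonlinearity is odd up to a term of
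sufficiently low order. In the plane, the principal part $|u|^{p-1}u$ tolerates forcing terms and
perturbations of sublinear growth. These results apply neither to $u^3+u^2$ nor to any $f$
with $\lambda_+\neq\lambda_-$. A method which avoids deformation from symmetry is proposed in \cite{MP}.
The preprint \cite{LL} announces infinitely many solutions without oddness under conditions of
Ambrosetti--Rabinowitz type. Its subject is neither the forced problem nor nonradial solutions, and we do not use it.

In a ball, oddness is not needed to produce infinitely many {\em radial}\/ solutions \cite{S2}, \cite{CK},
because these are distinguished by their number of zeros. That invariant is lost for nonradial solutions, and so
it is of no help when $h$ is not radial. Least energy nodal solutions are known to be nonradial \cite{AP}.
For the odd power, Kajikiya \cite{Ka} found infinitely many nonradial solutions by showing that
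minimax values outnumber radial critical values. We are not aware of an earlier proof of (i) or (ii)
when $f$ is not a low order perturbation of an odd function.

We let rotations take the place of the map $u\mapsto-u$. A circle action was used in this way by
Bahri and Berestycki \cite{BB2} for forced Hamiltonian systems, where the fixed points are the constants.
Here the fixed points are all the radial functions. They carry a superlinear problem of their own, whose very low
sublevel sets are contractible, so there is no equivariant topology at infinity from which to start a minimax scheme.

We work instead inside the gaps between radial critical values. Nehari-type constraints on the nodal
components, as in \cite{N} and \cite{BW}, yield many wide gaps in which the radial sublevel sets have
nontrivial cohomology. By the localization theorem, the full sublevel sets have nontrivial cohomology as well.
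But in the full space every class dies after a much smaller change of level, since one can make room for a
small bump near the boundary. Hence each of these gaps contains many critical values, and a count in the
spirit of \cite{Ka} gives (i). For (ii) we bound the number of times that the cohomology can be renewed inside one gap
by a Morse index, which is estimated as in \cite{BL} and \cite{T}. Quantitative Smith-type arguments of a related kind
are used in Floer theory, see \cite{Sh}.

The method has two limitations. It needs the radial functions to be the fixed points of a torus, and so it does not
cover balls of higher dimension. It also leaves (ii) open for $p\geq3$.

Section~2 contains estimates and a uniqueness result for large radial solutions. The gaps are constructed in
Section~3. In Section~4 we find critical values inside them and prove Theorem~\ref{main}.

\section{Estimates for radial solutions}
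We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ independent of the large parameter under consideration, and
$A\asymp B$ if $A\lesssim B\lesssim A$. Two exponents will recur,
$$
\beta=\frac{p-1}{2(p+1)}\in\Big(0,\frac12\Big),\qquad
\gamma=\frac{2(p+1)}{p+3}=\frac1{1-\beta}\in(1,2).
$$
It follows from (\ref{hyp}) that, as $|s|\to\infty$, we have $F(s)\asymp|s|^{p+1}$ and
\begin{equation}\label{asym}
sf(s)-(p+1)F(s)=o(|s|^{p+1}),\qquad sf'(s)-pf(s)=o(|s|^p).
\end{equation}
Let $u=u_\alpha$ solve
$$
u''+\frac{u'}{r}+f(u)=0,\qquad u(0)=\alpha,\quad u'(0)=0,
$$
and put $\E=\frac12(u')^2+F(u)$. Then
\begin{equation}\label{energy}
\E'=-\frac{(u')^2}{r},\qquad (r^2\E)'=2rF(u).
\end{equation}
In particular $u_\alpha$ exists on $[0,1]$. It depends in a $C^1$ way on $\alpha$, and the radial solutions of
(\ref{free}) are the $u_\alpha$ with $u_\alpha(1)=0$. In this section $o(1)$ tends to zero as $|\alpha|\to\infty$,
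uniformly in $r\in(0,1]$.

Let $|\alpha|$ be large. From $F(u)\leq F(\alpha)$ we get $|u|\lesssim|\alpha|$, and the equation then gives
$|u(r)-\alpha|\lesssim|\alpha|^pr^2$. So there is $r_0\asymp|\alpha|^{-(p-1)/2}$ such that
\begin{equation}\label{core}
|u-\alpha|\leq|\alpha|/2\quad\mbox{on}\ [0,r_0].
\end{equation}
Since $F$ is bounded below, (\ref{energy}) and (\ref{core}) imply
\begin{equation}\label{lower}
r^2\E(r)\gtrsim\alpha^2\quad\mbox{for}\ r_0\leq r\leq1.
\end{equation}
Thus $\E\geq\E(1)\gtrsim\alpha^2$ on $[0,1]$. Consequently
\begin{equation}\label{equiv}
\E\asymp(u')^2+|u|^{p+1}\asymp(u')^2+uf(u),
\end{equation}
and $\psi(u)=o(1)\,\E$ for every continuous $\psi$ with $\psi(s)=o(|s|^{p+1})$ at infinity.
The rate at which $\E$ decays is described in
\begin{Lem}\label{decay}
Let $\eps>0$. For large $|\alpha|$, with constants depending on $\eps$,
\begin{enumerate}
\item[{\rm (a)}] $\E(s)\lesssim(r/s)^{\gamma+\eps}\,\E(r)$ for $0<s\leq r\leq1$,
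\item[{\rm (b)}] $\E(1)\lesssim|\alpha|^{2\gamma+\eps}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\kappa=1-\gamma/2=\gamma/(p+1)$ and $P=r^\gamma(\E+\kappa uu'/r)$. A computation gives
$$
P'=\kappa r^{\gamma-1}\Big((p+1)F(u)-uf(u)-2\kappa\frac{uu'}{r}\Big).
$$
By (\ref{equiv}), $|uu'|\lesssim\E^{1-\beta}$. If $T\geq1$ and $r\geq Tr_0$, then (\ref{lower}) yields
$r\E^\beta\gtrsim r^{1-2\beta}|\alpha|^{2\beta}\gtrsim T^{1-2\beta}$, so that
$|uu'|/r\lesssim T^{2\beta-1}\E$. We fix a large $T$, and then take $|\alpha|$ large and use (\ref{asym}).
On $[Tr_0,1]$ we obtain $\frac12r^\gamma\E\leq P\leq2r^\gamma\E$ and $|P'|\leq\eps P/r$. Hence
$$
\frac14\Big(\frac rs\Big)^{\gamma-\eps}\leq\frac{\E(s)}{\E(r)}\leq4\Big(\frac rs\Big)^{\gamma+\eps}
\quad\mbox{for}\ Tr_0\leq s\leq r\leq1.
$$
On $[0,Tr_0]$ we have $\E\asymp|\alpha|^{p+1}$, by (\ref{lower}) and the monotonicity of $\E$.
This proves (a), and also $\E(1)\lesssim|\alpha|^{p+1}r_0^{\gamma-\eps}$.
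As $p+1-\gamma(p-1)/2=2\gamma$ and $\eps$ is arbitrary, (b) follows.
\end{proof}

Next we show that $u_\alpha$ oscillates faster as $|\alpha|$ increases. As is customary in uniqueness
proofs (see \cite{Kw}), we compare $\partial_\alpha u$ with the generator of the scaling of the pure power equation.
\begin{Lem}\label{twist}
For large $|\alpha|$, the function $w=\alpha\,\partial_\alpha u_\alpha$ satisfies $u'w-uw'>0$ on $(0,1]$.
\end{Lem}
\begin{proof}
Let $Lv=v''+v'/r+f'(u)v$ and $W(v_1,v_2)=r(v_1'v_2-v_1v_2')$, so that
$W(v_1,v_2)'=r(v_2Lv_1-v_1Lv_2)$. Define
$$
\omega=\frac2{p-1},\quad z=ru'+\omega u,\quad g(s)=\omega\big(sf'(s)-pf(s)\big),\quad G(s)=\int_0^sg.
$$
Then $Lw=0$, $Lu=uf'(u)-f(u)$ and $Lz=g(u)$. By (\ref{asym}) and (\ref{equiv}),
\begin{equation}\label{errors}
|u\,Lu|\lesssim\E,\qquad|ug(u)|+|G(u)|=o(1)\,\E,
\end{equation}
and
$$
D:=W(u,z)=r^2\big((u')^2+uf(u)\big)\asymp r^2\E.
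$$
So on $(0,1]$ we may write $(w,w')=A\,(z,z')+B\,(u,u')$, where $AD=W(u,w)$ and $BD=-W(z,w)$.
We must show that $A>0$. Differentiating these two identities, we find
\begin{eqnarray}
DA'&=&r\big(Bu\,Lu+Aug(u)\big),\label{eqA}\\
\big(BD+Ar^2G(u)\big)'&=&(r^2A'+2rA)G(u)-rug(u)(\omega A+B).\label{eqB}
\end{eqnarray}
At the origin $A$ and $B$ have the limits
$$
A(0)=\frac{\alpha f'(\alpha)-f(\alpha)}{2f(\alpha)}=\frac{p-1}2+o(1),\qquad
B(0)=-\frac{g(\alpha)}{2f(\alpha)}=o(1).
$$
Fix $\nu\in(0,2-\gamma)$. By (\ref{errors}) and (\ref{eqA}) there is $\eta\in(0,1)$, independent of $\alpha$, such that
for large $|\alpha|$ the inequality $|B(s)|\leq\eta A(s)$ implies $s|A'(s)|\leq\frac\nu2A(s)$.

Suppose that $|B|<\eta A$ on $(0,r)$, as is the case for small $r$. Then $A(r)>0$, and
$A(s)\leq(r/s)^{\nu/2}A(r)$ for $s\leq r$. Lemma~\ref{decay}~(a) gives
$s^2\E(s)\lesssim(s/r)^\nu r^2\E(r)$. At a point $s\leq r$, the right-hand side of (\ref{eqB}) is
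$o(1)\,s\E(s)A(s)$. Integrating (\ref{eqB}) and using (\ref{errors}) once more,
$$
|B(r)|D(r)\leq o(1)\,A(r)\,r^2\E(r)\Big(1+\int_0^r\Big(\frac sr\Big)^{\nu/2}\frac{ds}s\Big).
$$
Thus $|B(r)|\leq o(1)A(r)<\eta A(r)$. By continuity, $|B|<\eta A$ on all of $(0,1]$.
\end{proof}

We denote by $X_\rad$ the space of radial functions in $H^1_0(\Omega)$.
\begin{Lem}\label{unique}
There is $\alpha_0>0$ such that, for each $k\geq1$ and each choice of sign, problem {\rm (\ref{free})} has at most one
radial solution $u$ with $\pm u(0)\geq\alpha_0$ and exactly $k$ zeros in $(0,1]$.
Such a solution is a nondegenerate critical point of $I|_{X_\rad}$ of Morse index $k$, and
$$
I(u)\asymp\E(1),\qquad k\lesssim I(u)^\beta.
$$
\end{Lem}
\begin{proof}
Write $(u,u')=\varrho\,(\cos\vartheta,-\sin\vartheta)$ with $\vartheta(0)=0$ and $\varrho\neq0$.
At the zeros of $u$ we have $\vartheta'=1$. So $u_\alpha$ solves (\ref{free}) and has $k$ zeros in $(0,1]$
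if and only if $\vartheta(1)=(k-\frac12)\pi$. By Lemma~\ref{twist},
$\alpha\,\partial_\alpha\vartheta=(u'w-uw')/\varrho^2>0$ at $r=1$. This gives uniqueness.

The same lemma shows that $w$ does not vanish at the zeros of $u$, and that $w/u$ is strictly decreasing on each nodal interval.
The quotient runs from $1$ to $-\infty$ on the first interval and from $+\infty$ to $-\infty$ on the others.
Hence $w(1)\neq0$ and $w$ has exactly $k$ zeros in $(0,1)$. Since $Lw=0$, Sturm's oscillation theorem gives
the nondegeneracy and the index.

By (\ref{energy}), $\pi\E(1)=\int_\Omega F(u)$, while $I(u)=\int_\Omega\big(\frac12uf(u)-F(u)\big)$.
So (\ref{asym}) implies $I(u)\asymp\E(1)$. Finally, Lemma~\ref{decay}~(a) gives
$f'(u)\lesssim\E^{2\beta}\lesssim\E(1)^{2\beta}r^{-4\beta}$. By Sturm comparison, between two zeros of $w$ there is a zero of
$J_0\big(C\E(1)^\beta r^{1-2\beta}\big)$, where $J_0$ is the Bessel function and $C$ is a constant.
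Therefore $k\lesssim\E(1)^\beta$.
\end{proof}

\section{Existence of wide gaps between radial levels}
We use singular cohomology with rational coefficients. For a functional $\Phi$ we write
$\Phi^c=\{\Phi<c\}$, and the subscript $\rad$ indicates intersection with $X_\rad$.
The norm of $H^1_0(\Omega)$ is $\|u\|=(\int_\Omega|\nabla u|^2)^{1/2}$, and that of $L^q(\Omega)$ is $|u|_q$.
Since $F(s)\geq C^{-1}|s|^{p+1}-C$, every $\varphi\neq0$ satisfies
\begin{equation}\label{ray}
\max_{t\geq0}I(t\varphi)\lesssim1+\big(\|\varphi\|/|\varphi|_{p+1}\big)^{1/\beta}.
\end{equation}
The aim of this section is
\begin{Prop}\label{gaps}
Let $\eps>0$. For all large $k$ there are numbers $a_k<b_k<a_{k+1}$ with
\begin{equation}\label{sizes}
a_k\asymp k^{1/\beta},\qquad b_k-a_k\gtrsim a_k^{1-\beta-\eps},
\end{equation}
and with the following property. Call $k$ {\em good}\/ if the restriction
$H^k(I^{b_k}_\rad)\to H^k(I^{a_k}_\rad)$ is not zero. Then, of any two consecutive large integers, at least one is good.
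\end{Prop}

We first change $f$ on a bounded set. Fix $q\in(1,p)$, and $s_0>0$ such that $s^2f'(s)>qsf(s)>0$ for $|s|\geq s_0$.
Let $q_\pm$ be the value of $sf'(s)/f(s)$ at $\pm s_0$. We put
$$
\ft(s)=f(\pm s_0)\,(|s|/s_0)^{q_\pm}\quad\mbox{for}\ 0\leq\pm s\leq s_0,
$$
and $\ft=f$ elsewhere. Then $\ft$ is $C^1$, it satisfies (\ref{hyp}), and $s^2\ft'(s)\geq qs\ft(s)>0$ for all $s\neq0$.
The corresponding functional $\It$ is $C^2$ and satisfies the Palais--Smale condition, and
$|I-\It|\leq M$ for a constant $M$. The results of Section~2 apply to $\ft$.

For $v\neq0$, the function $t\mapsto\It(tv)$ has a unique positive critical point, a nondegenerate maximum.
Moreover,
\begin{equation}\label{nehari}
v\neq0,\quad\It'(v)v=0\quad\Longrightarrow\quad\It(v)\geq\Big(\frac12-\frac1{q+1}\Big)\|v\|^2\gtrsim1.
\end{equation}
\begin{Def}
$\N_k^\pm$ is the set of sums $u=u_1+\dots+u_k$ of nonzero functions in $X_\rad$ such that, for some
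radii $0=t_0<t_1<\dots<t_k=1$ and all $j$,
\begin{enumerate}
\item[{\rm (a)}] $u_j$ vanishes outside $\{t_{j-1}\leq|x|\leq t_j\}$,
\item[{\rm (b)}] $\pm(-1)^{j-1}u_j\geq0$,
\item[{\rm (c)}] $\It'(u_j)u_j=0$.
\end{enumerate}
We denote by $c_k^\pm$ the infimum of $\It$ on $\N_k^\pm$.
\end{Def}
The next lemma is the classical result of \cite{N} and \cite{BW}. We recall the argument.
\begin{Lem}\label{attained}
The infimum $c_k^\pm$ is attained at a radial critical point $u$ of $\It$ which has exactly $k$ zeros in $(0,1]$
and satisfies $\pm u(0)>0$.
\end{Lem}
\begin{proof}
By (\ref{nehari}), a minimizing sequence is bounded. Along a subsequence the radii converge, and each
component $u_j^n$ converges to some $v_j$, weakly in $H^1_0(\Omega)$ and strongly in $L^{p+1}(\Omega)$.
Since $\int_\Omega\ft(u_j^n)u_j^n=\|u_j^n\|^2\gtrsim1$, no $v_j$ is zero, and so the limit radii are distinct.
Choose $\tau_j>0$ such that $u_j=\tau_jv_j$ satisfies (c). Then
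$\It(u_j)\leq\liminf\It(\tau_ju_j^n)\leq\liminf\It(u_j^n)$, and $u=\sum u_j$ is a minimizer.

Each $u_j$ minimizes $\It$ under the constraint (c) among the radial functions of its sign in its annulus or disc.
It is therefore a radial ground state there for the odd extension of one half of $\ft$. So it solves the equation there,
has no interior zeros, and has nonzero derivative on the boundary.
Now move $t_j$, for some $0<j<k$, with unit speed by radial diffeomorphisms, and rescale $u_j$ and $u_{j+1}$ so as to keep (c).
By (c) the rescaling has no first order effect, and the derivative of the energy is
$\pi t_j\big(u_{j+1}'(t_j)^2-u_j'(t_j)^2\big)$. This must vanish. The two one-sided derivatives have the same sign by (b),
so they agree, and $u$ solves the equation in $\Omega$.
\end{proof}

Consecutive levels are far apart because the first and the last components of a minimizer both have large energy.
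\begin{Lem}\label{spacing}
Let $\eps>0$. For large $k$ we have $c_k^\pm\asymp k^{1/\beta}$ and
$$
\min\{c_{k+1}^+,c_{k+1}^-\}-\max\{c_k^+,c_k^-\}\gtrsim k^{(1-\beta-\eps)/\beta}.
$$
\end{Lem}
\begin{proof}
If $u(0)$ stays bounded, so does $\ft(u)/u$, and then so does the number of zeros of a nontrivial solution $u$.
Hence the minimizers satisfy $|u(0)|\to\infty$ as $k\to\infty$, and Lemma~\ref{unique} gives $c_k^\pm\gtrsim k^{1/\beta}$.
For the reverse bound, divide $\{\frac12<|x|<1\}$ into $k$ annuli of equal width. Place in them
radial bumps $\varphi_j$ of alternating signs, with $\|\varphi_j\|^2\asymp k$ and $|\varphi_j|_{p+1}^{p+1}\asymp1/k$.
By (\ref{ray}), applied to $\It$, we get $c_k^\pm\lesssim k\cdot k^{(1-\beta)/\beta}=k^{1/\beta}$.

Let $u=u_1+\dots+u_{k+1}$ be a minimizer for $c_{k+1}^\pm$, and let $\alpha=u(0)$. Then
$u-u_{k+1}\in\N_k^\pm$ and $u-u_1\in\N_k^\mp$, so
$$
c_{k+1}^\pm\geq c_k^\pm+\It(u_{k+1}),\qquad c_{k+1}^\pm\geq c_k^\mp+\It(u_1).
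$$
By (\ref{nehari}), (\ref{core}) and Lemma~\ref{decay}~(b),
$$
\It(u_1)\gtrsim\|u_1\|^2=\int_\Omega\ft(u_1)u_1\gtrsim r_0^2|\alpha|^{p+1}\asymp\alpha^2\gtrsim\E(1)^{1-\beta-\eps}.
$$
On $[\frac12,1]$ we have $\E\lesssim\E(1)$, hence $|u''|\lesssim\E(1)^{p/(p+1)}$, while $u'(1)^2=2\E(1)$.
So $|u'|\geq\frac12|u'(1)|$ on an interval which ends at $1$ and has length comparable to $\E(1)^{-\beta}$.
This interval lies in the last nodal region, and therefore
$\It(u_{k+1})\gtrsim\|u_{k+1}\|^2\gtrsim\E(1)^{1-\beta}$.
It remains to note that $\E(1)\asymp\It(u)\asymp k^{1/\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gaps}]
Set
$$
a_k=\max\{c_k^+,c_k^-\}+M+1,\qquad b_k=\min\{c_{k+1}^+,c_{k+1}^-\}-M-1.
$$
Lemma~\ref{spacing} gives (\ref{sizes}). By Lemmas~\ref{unique} and \ref{attained}, the radial critical points of $\It$ of
large energy are precisely the minimizers for $c_j^+$ and $c_j^-$, with $j$ large, and these two are nondegenerate of index $j$.
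Let $Y_k=\It^{\,a_k-M}_\rad$. Morse theory (see \cite{Ch}) gives $H^{k+1}(Y_{k+1},Y_k)=\Q^2$. The exact sequence
$$
H^k(Y_k)\longrightarrow H^{k+1}(Y_{k+1},Y_k)\longrightarrow H^{k+1}(Y_{k+1})
$$
shows that $H^k(Y_k)\neq0$ or $H^{k+1}(Y_{k+1})\neq0$. Since $\It|_{X_\rad}$ has no critical value in $[a_k-M,b_k+M]$,
the composition of the inclusions
$$
Y_k\subset I^{a_k}_\rad\subset I^{b_k}_\rad\subset\It^{\,b_k+M}_\rad
$$
is a homotopy equivalence. So $k$ is good whenever $H^k(Y_k)\neq0$.
\end{proof}

\section{A radial gap contains critical values}
Fix $\ell\geq1$, and let $X$ be the subspace of $H^1_0(\Omega)$ of functions invariant under the rotation by $2\pi/\ell$.
From now on functionals and their sublevel sets are taken in $X$. By symmetric criticality, the critical points of $I$ on $X$
solve (\ref{free}). The circle $S^1$ acts on $X$ by rotations and preserves $I$, and its fixed point set is $X_\rad$.

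Fix $R>0$. For $y\in X$ with $\|y\|\leq R$, let $I_y(u)=I(u)-\langle y,u\rangle$. If $2<\mu<p+1$, then (\ref{asym}) gives
\begin{equation}\label{ar}
\mu I_y(u)-I_y'(u)u\geq C^{-1}\big(\|u\|^2+|u|_{p+1}^{p+1}\big)-C.
\end{equation}
So the $C^2$ functional $I_y$ satisfies the Palais--Smale condition. By (\ref{ar}) we may also fix $K$ such that, for all $b\geq1$,
\begin{equation}\label{rho}
I_y(u)\leq b,\quad|u|_{p+1}\geq\rho:=Kb^{1/(p+1)}\quad\Longrightarrow\quad I_y'(u)u<0.
\end{equation}
Given $b$, we define for $c\leq b$ the pairs of open sets
\begin{eqnarray*}
\cP_y^c&=&\big(I_y^c\cap\{|u|_{p+1}<3\rho\},\ I_y^c\cap\{2\rho<|u|_{p+1}<3\rho\}\big),\\
\cQ_y^c&=&\big(I_y^c,\ I_y^c\cap\{|u|_{p+1}>\rho\}\big),
\end{eqnarray*}
and we omit $y$ when it is zero. On $\cP_y^c$ we have $\|u\|^2\lesssim b$.
The following lemma allows us to work on these bounded sets.
\begin{Lem}\label{pairs}
For $c\leq b$, both $H^*(\cP_y^c)$ and $H^*(\cQ_y^c)$ are isomorphic to the reduced cohomology $\Ht^*(I_y^c)$.
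For $c\leq c'\leq b$, the inclusions $\cP_y^c\subset\cP_y^{c'}$ and $\cP_y^c\subset\cQ_y^{c'}$ both induce the restriction
$\Ht^*(I_y^{c'})\to\Ht^*(I_y^c)$. The same holds in $X_\rad$.
\end{Lem}
\begin{proof}
Let $\rho'\geq\rho$. Along each ray from the origin $I_y$ tends to $-\infty$. By (\ref{rho}), the ray meets the open set
$I_y^c\cap\{|u|_{p+1}>\rho'\}$ in a half-line. This set is therefore homotopy equivalent to the unit sphere of an infinite
dimensional Hilbert space, and so it is contractible. Apply this with $\rho'=\rho$ and with $\rho'=2\rho$, and in the second case
excise $\{|u|_{p+1}\geq3\rho\}$. All the isomorphisms are induced by inclusions, so they commute with restrictions.
\end{proof}

In contrast with Proposition~\ref{gaps}, cohomology classes in $X$ are short-lived.
\begin{Lem}\label{short}
There is $C_0$ such that, for large $c$ and $\sigma(c)=C_0c^{4/(p+3)}$, the restriction
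$\Ht^*(I^{c+\sigma(c)})\to\Ht^*(I^c)$ is zero.
\end{Lem}
\begin{proof}
Take $b=2c$ and $\tau=c^{-(p-1)/(p+3)}$. For $u$ in $\cP^c$ and $1-\tau\leq t\leq1$, let $u_t(x)=u(x/t)$, extended by zero.
Then $|u_t|_{p+1}\geq\frac12|u|_{p+1}$ and
$$
I(u_t)=I(u)+(1-t^2)\int_\Omega F(u)\leq I(u)+C\tau c.
$$
Let $\varphi\in X$ be a sum of $\ell$ bumps of height one and radius $\tau/3$, supported in $\{1-\tau<|x|<1\}$.
We have $\|\varphi\|\asymp1$ and $|\varphi|_{p+1}\asymp\tau^{2/(p+1)}$. The supports of $u_{1-\tau}$ and $\varphi$ are disjoint,
so (\ref{ray}) gives, for $s\geq0$,
$$
I(u_{1-\tau}+s\varphi)=I(u_{1-\tau})+I(s\varphi)\leq I(u)+C\tau c+C\tau^{-4/(p-1)}.
$$
Both error terms are multiples of $c^{4/(p+3)}$. Also, $|u_{1-\tau}+s\varphi|_{p+1}$ increases with $s$, and it exceeds $\rho$
once $s|\varphi|_{p+1}>\rho$. We have thus deformed the inclusion $\cP^c\subset\cQ^{c+\sigma(c)}$, through maps of pairs, to a map with
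values in the second set of $\cQ^{c+\sigma(c)}$. The result follows from Lemma~\ref{pairs}.
\end{proof}

To bound the degree of a class we use an estimate of Birman and Solomyak \cite{BS}:
for $q>1$, the number of negative Dirichlet eigenvalues of $-\Delta-V$ in $\Omega$ is at most $C_q|V|_q$.
Degenerate critical points are removed by a perturbation, in the manner of \cite{MPr}.
\begin{Lem}\label{degree}
There is $C_1$ such that, if $b\geq1$, $c<c'\leq b$ and $j>d(b):=C_1b^{2\beta}$, then the restriction
$\Ht^j(I^{c'})\to\Ht^j(I^c)$ is zero.
\end{Lem}
\begin{proof}
Let $\delta=(c'-c)/3$. The map $\nabla I$ is $C^1$ and Fredholm of index zero, so by the Sard--Smale theorem it has arbitrarily
small regular values $y$. For such a $y$, the functional $I_y$ has finitely many critical points with $I_y\leq b$, all
nondegenerate. They satisfy $|u|_{p+1}<\rho$ by (\ref{rho}). Their Morse indices are thus at most
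$C|f'(u)|_{(p+1)/(p-1)}\leq C_1b^{2\beta}$.

Let $c''\in(c+\delta,c'-\delta)$ be a regular value of $I_y$. Very low sublevel sets of $I_y$ lie in
$\{|u|_{p+1}>\rho\}$, and so they are contractible by the proof of Lemma~\ref{pairs}. Up to homotopy, $I_y^{c''}$ is obtained from
one of them by attaching cells of dimension at most $d(b)$. Hence $\Ht^j(I_y^{c''})=0$. If $y$ is small enough,
$\cP^c\subset\cP_y^{c''}\subset\cP^{c'}$, and Lemma~\ref{pairs} finishes the proof.
\end{proof}

We now bring in the Borel cohomology $H^*_{S^1}$, which is a module over $\Q[e]$ with $\deg e=2$.
If the action on a pair is trivial, then $H^*_{S^1}=\Q[e]\otimes H^*$ for that pair. We need two standard facts
(see \cite[Chapter~III]{tD}). The first is the Gysin sequence: for an invariant pair $(U,V)$,
\begin{equation}\label{gysin}
H^{j-2}_{S^1}(U,V)\stackrel{e}{\longrightarrow}H^j_{S^1}(U,V)\longrightarrow H^j(U,V)
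\end{equation}
is exact and natural. The second is the localization theorem. Let $V\subset U$ be invariant open subsets of a
finite dimensional representation of $S^1$, and let $\xi$ be a cohomology class of the pair of their fixed point sets.
Then, for some $N$, the class $e^N\otimes\xi$ is the restriction of an element of $H^*_{S^1}(U,V)$.
\begin{Lem}\label{smith}
Let $1\leq a<b$, and suppose that $H^k(I^b_\rad)\to H^k(I^a_\rad)$ is not zero for some $k\geq1$.
\begin{enumerate}
\item[{\rm (a)}] If $a\leq c<b$, then $\Ht^*(I^c)\neq0$.
\item[{\rm (b)}] If $a\leq c_0<c_1<\dots<c_n<b$ and all the restrictions $\Ht^*(I^{c_i})\to\Ht^*(I^{c_{i-1}})$ are zero,
then $2n\leq d(b)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Choose $\xi\in H^k(I^b_\rad)$ with nonzero restriction to $I^a_\rad$. By Lemma~\ref{pairs} we may regard $\xi$ as a class of
$\cQ^b_\rad$. Fix $c\in[a,b)$. Let $\Pi$ be the orthogonal projection of $X$ onto a finite sum $Z$ of eigenspaces of the Laplacian.
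It commutes with rotations. By compactness of the Sobolev embedding, we can choose $Z$ so that $|u-\Pi u|_{p+1}$ is
as small as we wish, uniformly on the bounded pair $\cP^c$. Since $\|(1-t)u+t\Pi u\|\leq\|u\|$, the maps
$$
u\mapsto(1-t)u+t\Pi u,\qquad0\leq t\leq1,
$$
then form an equivariant homotopy of maps of pairs $\cP^c\to\cQ^b$. By localization, some class in
$H^*_{S^1}(\cQ^b\cap Z)$ restricts to $e^N\otimes\xi$ on $\cQ^b_\rad\cap Z$. Its pull-back by $\Pi$ belongs to $H^*_{S^1}(\cP^c)$
and, thanks to the homotopy, restricts to $e^N\otimes\xi$ on $\cP^c_\rad$. By excision we obtain a homogeneous class
$x\in H^*_{S^1}(I^c)$ which restricts to $e^N\otimes\xi$ on $I^c_\rad$.

For $t>0$ let $A_t=H^*_{S^1}(I^t,\{0\})$. This is the kernel of the restriction $H^*_{S^1}(I^t)\to H^*_{S^1}(\{0\})$.
Since $k\geq1$, we have $x\in A_c$. The restriction of $x$ to $A_t$ is nonzero for every $t\in[a,c]$, because
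it is nonzero on $I^a_\rad$.\\
(a) If $\Ht^*(I^c)=0$, then $A_c=eA_c$ by (\ref{gysin}). As $A_c$ has no elements of negative degree, $A_c=0$. This is a contradiction.\\
(b) Take $c\in(c_n,b)$, and pass from $c$ down to $c_n$ in $\deg x$ steps. By Lemma~\ref{degree} and (\ref{gysin}), a class of degree
greater than $d(b)$ becomes divisible by $e$ after one such step. So the restriction of $x$ to $A_{c_n}$ has the form $e^ix'$ with
$\deg x'\leq d(b)$. By hypothesis and (\ref{gysin}), each of the $n$ steps from $c_n$ to $c_0$ extracts one more factor $e$.
The restriction of $x$ to $A_{c_0}$ is therefore $e^{i+n}x''$ with $\deg x''\leq d(b)-2n$. Since $x''\neq0$, we get $2n\leq d(b)$.
\end{proof}

It remains to compare the exponents.
\begin{proof}[Proof of Theorem~\ref{main}]
Since $\beta<\frac{p-1}{p+3}$, we can apply Proposition~\ref{gaps} with $\eps$ so small that
\begin{equation}\label{margin}
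1-\beta-\eps-\frac4{p+3}=\frac{p-1}{p+3}-\beta-\eps>0.
\end{equation}
(i) Let $k$ be large and good, and suppose $[c,c+\sigma(c)]\subset[a_k,b_k]$. If $[c,c+\sigma(c)]$ contained no critical value of $I$,
the restriction in Lemma~\ref{short} would be an isomorphism. Then $\Ht^*(I^c)=0$, contrary to Lemma~\ref{smith}~(a).
By (\ref{sizes}) and (\ref{margin}), the number of critical values in $[a_k,b_k]$ is thus at least a constant times
$a_k^{\frac{p-1}{p+3}-\beta-\eps}$.

For a suitable $C$ and all large $E$, the interval $[E/C,E]$ contains $\gtrsim E^\beta$ of the disjoint intervals $[a_k,b_k]$ with $k$ good.
So it contains $\gtrsim E^{\frac{p-1}{p+3}-\eps}$ critical values of $I$ on $X$. Radial solutions with $|u(0)|\leq\alpha_0$ have
bounded energy. By Lemma~\ref{unique}, there are $\lesssim E^\beta$ other radial solutions with $I\leq E$.
In view of (\ref{margin}), $\gtrsim E^{\frac{p-1}{p+3}-\eps}$ critical values in $[E/C,E]$ belong to nonradial solutions only.
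As $\eps$ can be taken arbitrarily small, (i) is proved.\\
(ii) Take $\ell=1$, define $y\in X$ by $\langle y,u\rangle=\int_\Omega hu$, and choose $R>\|y\|$.
The critical points of $I_y$ are the weak solutions of (\ref{forced}). The condition $p<3$ means $2\beta<\frac12$,
so we may also assume $\frac12-\eps>2\beta$. We claim that $I_y$ has a critical value in $[a_k,b_k]$ for every large good $k$.
Since $a_k\to\infty$, this proves (ii).

Suppose it has none, and write $a=a_k$, $b=b_k$, so that $a\asymp b$. On $\{|u|_{p+1}<3\rho\}$ we have
$|I-I_y|\leq\delta:=Cb^{1/(p+1)}$. By (\ref{sizes}) and (\ref{margin}), $b-a$ is much larger than $\delta+\sigma(b)$. Hence
$$
\cP_y^a\subset\cP^{a+\delta}\subset\cP^{a+\delta+\sigma(a+\delta)}\subset\cP_y^b.
$$
Lemmas~\ref{pairs} and \ref{short} show that the restriction $\Ht^*(I_y^b)\to\Ht^*(I_y^a)$ is zero. But all inclusions between the sets
$I_y^c$, $a\leq c\leq b$, are homotopy equivalences. So $\Ht^*(I_y^c)=0$ for all these $c$.

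Let $c_i=a+2i\delta$, and let $n$ be the largest integer with $c_n<b$. The inclusions
$\cP^{c_{i-1}}\subset\cP_y^{c_{i-1}+\delta}\subset\cP^{c_i}$ show that $\Ht^*(I^{c_i})\to\Ht^*(I^{c_{i-1}})$ is zero for $1\leq i\leq n$.
Using $1-\beta-\frac1{p+1}=\frac12$ and Lemma~\ref{smith}~(b), we obtain
$$
b^{\frac12-\eps}\lesssim\frac{b-a}\delta\leq2n+2\lesssim b^{2\beta}.
$$
This is impossible for large $k$.
\end{proof}

\end{document}
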